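\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{condition}{Condition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bn}{\bar\nabla}

\begin{document}

\title{\bf Exact Controllability of Semilinear Stochastic Hyperbolic Equations
with First-Order Nonlinearities}
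\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exact controllability in the energy space for multidimensional wave equations
whose nonlinearity is an arbitrary globally Lipschitz function of the state and of its
first derivatives. The equation may be deterministic or stochastic. In the stochastic case
the drift may also depend on the controls acting in the diffusion. We assume no smallness,
sign or smoothness, and the control time depends only on the geometry. The controls are
obtained from a Carleman-weighted fixed-point iteration that converges from any initial
guess. Its analysis rests on a Carleman estimate with an additional Hardy-type factor, which
makes the martingale terms small. We also prove a converse for deterministic systems:
uniform controllability of the Lipschitz class forces the existence of weights for which
the iteration contracts. The geometric control condition alone does not provide such weights.
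\end{abstract}

\noindent{\bf Keywords}. Semilinear stochastic hyperbolic equations, exact controllability,
gradient-dependent nonlinearity, fixed-point iteration, Carleman estimate.

\section{Introduction}

Fix $T>0$. Let $W$ be a real Brownian motion on a complete probability space
$(\Omega,\mathcal F,\mathbb P)$, with augmented natural filtration $\{\mathcal F_t\}_{t\ge0}$.
If $E$ is a separable Hilbert space, $L^2_{\mathbb F}(0,T;E)$ stands for the square integrable,
progressively measurable $E$-valued processes, and $L^2_{\mathcal F_T}(\Omega;E)$ for the square
integrable, $\mathcal F_T$-measurable $E$-valued random variables.

Let $\overline G$ be a smooth compact connected Riemannian manifold of dimension $n\ge1$, with
interior $G$, boundary $\Gamma$ (possibly empty) and outward unit normal $\nu$. We write $\nabla$
and $\Delta$ for its gradient and Laplacian. The main example is a bounded smooth domain of
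$\R^n$. Smooth elliptic operators $\sum(b^{jk}y_{x_j})_{x_k}$ are also covered, because they
differ from a Laplace--Beltrami operator by first-order terms. The control region $G_0$ is a
relatively open subset of $\overline G$, with indicator function $\chi_{G_0}$. Put
\[
Q=(0,T)\times G,\quad \Sigma=(0,T)\times\Gamma,\quad Q_0=(0,T)\times G_0,\quad
K=\overline G\setminus G_0 .
\]
Let $N\ge1$ and $\cH=H^1_0(G;\R^N)\times L^2(G;\R^N)$. For $Y=(y,\hat y)\in\cH$ set
$DY=(y,\hat y,\nabla y)$, and take $|DY|_{L^2(G)}$ as the norm of $Y$. For a deterministic
function $y(t,x)$ we write $Dy=(y,y_t,\nabla y)$.

We study the following semilinear version of the refined stochastic wave equation of
L\"u and Zhang \cite{LZ19}:
\begin{equation}\label{eqS}
\left\{\begin{aligned}
&dy=\hat y\,dt+(by+v_1)\,dW &&\text{in }Q,\\
&d\hat y-\Delta y\,dt=\big[F(DY,Dv)+\chi_{G_0}h\big]dt+\big[\sigma(DY)+v_2\big]dW&&\text{in }Q,\\
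&y=0&&\text{on }\Sigma,\\
&Y(0)=Y_0 .
\end{aligned}\right.
\end{equation}
The state is $Y=(y,\hat y)$. The controls are $h\in L^2_{\mathbb F}(0,T;L^2(G_0;\R^N))$ and
$v=(v_1,v_2)\in L^2_{\mathbb F}(0,T;\cH)$. The coefficients also depend on $(t,\omega,x)$,
and satisfy the following.

\begin{condition}\label{conF}
\begin{enumerate}[(1)]
\item $F$, $\sigma$ and the scalar $b$ are progressively measurable in $(t,\omega)$, jointly
with the other variables, and $F(0,0),\sigma(0)\in L^2_{\mathbb F}(0,T;L^2(G;\R^N))$.
\item There is $L>0$ such that, for a.e.\ $(t,\omega,x)$ and all $p,p',\tilde p,\tilde p'$,
\[
|F(p,p')-F(\tilde p,\tilde p')|\le L\big(|p-\tilde p|+|p'-\tilde p'|\big),\qquad
|\sigma(p)-\sigma(\tilde p)|\le L|p-\tilde p| .
\]
\item $b$ takes values in $W^{1,\infty}(G)$ and $|b|+|\nabla b|\le L$.
\end{enumerate}
\end{condition}

For each $Y_0\in\cH$ and each choice of controls, \eqref{eqS} has a unique mild solution, with
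continuous paths in $\cH$ (see \cite{LZ21}). When nothing is random and $b,\sigma,v$ vanish, the
system reduces to
\begin{equation}\label{eqD}
y_{tt}-\Delta y=F(t,x,y,y_t,\nabla y)+\chi_{G_0}h\ \text{ in }Q,\qquad y=0\ \text{ on }\Sigma .
\end{equation}

Nonlinear damping and convection lead to terms that contain $y_t$ and $\nabla y$. In a random
environment, an action on the diffusion usually has a side effect on the drift \cite{LZ19},
and this is the reason for the argument $Dv$ of $F$. The question is whether such terms can
destroy controllability.

\begin{problem}\label{prob1}
Given $Y_0\in\cH$ and $Y_T\in L^2_{\mathcal F_T}(\Omega;\cH)$, find controls such that the solution
of \eqref{eqS} satisfies $Y(T)=Y_T$. For deterministic data, do the same for \eqref{eqD} with
the single control $h$.
\end{problem}

Our geometric hypothesis involves light rays. Call a function $\phi(t,x)$ \emph{null-convex} at
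a point if its Hessian for the product metric is positive there on every vector $(1,e)$ with
$|e|=1$.

\begin{condition}\label{conG}
There are $\phi\in C^\infty([0,T]\times\overline G)$ and $t_0\in(0,T)$ such that:
\begin{enumerate}[(i)]
\item $\phi<0$ on $\{0,T\}\times K$, and $\phi>0$ on $\{t_0\}\times K$;
\item $\phi$ is null-convex at each point of $[0,T]\times K$ where $\phi\ge0$;
\item $\partial_\nu\phi\le0$ at each point of $[0,T]\times(K\cap\Gamma)$ where $\phi\ge0$.
\end{enumerate}
\end{condition}

\begin{remark}\label{rkG}
Suppose $\psi\in C^\infty(\overline G)$ satisfies $\nabla^2\psi(e,e)\ge2|e|^2$ on $K$ and
$\partial_\nu\psi\le0$ on $K\cap\Gamma$. Then Condition \ref{conG} holds whenever
\[
T>2\big(\max\nolimits_K\psi-\min\nolimits_K\psi\big)^{1/2}.
\]
Indeed, take $\phi=\psi-\min_K\psi+\delta-c(t-T/2)^2$ with $\delta>0$ small and $c<1$ close to $1$.
For $G\subset\R^n$ and $\psi=|x-x_0|^2$ this includes the classical multiplier setting:
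$G_0\supset\{x\in\Gamma\mid(x-x_0)\cdot\nu>0\}$ and $T>2\max_K|x-x_0|$. The point $x_0\in\R^n$
is arbitrary, since $\phi$ may have critical points. If $G$ is a ball and $G_0$ is a collar of
its boundary, the threshold is the diameter of $K$, which is optimal already for $F=0$.
\end{remark}

For nonlinearities $F=F(y)$, exact controllability of \eqref{eqD} has a long history, and
slightly superlinear growth is allowed
\cite{Zu90,Zu93,LT91,Im02,FYZ07,DZZ08,BLM23,CLM23}. The classical proofs rely on the
compactness of $y\mapsto F(y)$, which is lost once $F$ contains $y_t$ or $\nabla y$. The
multidimensional problem with such terms is raised in the surveys \cite{Zu07,Zh10}. To our
knowledge it has remained open for general Lipschitz $F$, even for $F=F(y_t)$. We know only of
partial results, due to Cui, Lu and Zhou, for damping terms with a monotone structure.

In the stochastic case compactness is unavailable even for $F=F(y)$, and the exact
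controllability results known to us are linear. Boundary control in $L^2\times H^{-1}$ is treated
in \cite{LZ19,LL24}, and internal control in the energy space in the recent paper \cite{LW26}. It
is also shown in \cite{LZ19} that the two controls in the diffusion have to act on all of $G$.

We solve Problem \ref{prob1} under Conditions \ref{conF} and \ref{conG}; see
Theorem \ref{thmMain} for \eqref{eqS} and Corollary \ref{corDet} for \eqref{eqD}. The time $T$
and the region $G_0$ do not depend on $L$, and the controls are Lipschitz functions of
$(Y_0,Y_T)$.

The method is taken from the work of L\"u and Wang \cite{LW25} on an inverse source problem,
which builds on \cite{NK22}. One freezes the nonlinearity at the previous iterate, minimizes a
quadratic functional with a Carleman weight, and uses the large parameter $\lambda$ of the weight
to obtain a contraction. No compactness is needed. Related fixed-point arguments have been used in
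control theory for stochastic parabolic equations \cite{HLP23} and for wave equations with
$F=F(y)$ \cite{BLM23,CLM23}. For Schr\"odinger equations with Lipschitz nonlinearities, see
\cite{ZL26}. We now explain what has to be added here.

\smallskip
{\bf Comparison with \cite{LW25}}.
The problem in \cite{LW25} is overdetermined, and the Carleman estimate is applied to the
difference of two solutions. Ours is underdetermined, so we need a right inverse of the wave
operator.
\begin{itemize}
\item This right inverse must gain a full derivative and a factor that tends to zero with
$1/\lambda$. It must also produce exact Cauchy data at the final time.
\item The noise in \cite{LW25} has order zero. Here the drift depends on the diffusion terms at
the level of the energy. The usual Carleman weight bounds these terms by a constant that does not
tend to zero. We obtain smallness from an extra factor $(1+\lambda(t-s))^\alpha$ and two Hardy
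inequalities (Lemma \ref{lemLocal} and Corollary \ref{corTrace}).
\end{itemize}

{\bf Comparison with \cite{Im02,FYZ07,CLM23}}.
The case $\alpha=0$ of Theorem \ref{thmCar} is, in dual form, close to the Carleman estimates with
right-hand side in $H^{-1}$ of \cite{Im02,FYZ07}. We give a different proof, by gluing local
solutions. It works under Condition \ref{conG} and for $\alpha>0$.

\smallskip
{\bf Comparison with \cite{LZ19,LL24,LW26}}.
As in \cite{LW26}, we build stochastic controls out of deterministic ones. We treat each
martingale increment of the source separately, starting at the time when it appears. This gives
a weighted bound on the diffusion controls, and hence allows a nonlinear dependence of the drift on
these controls, of any size, without increasing $T$.

\smallskip
Section \ref{secCar} contains the Carleman estimate. In Section \ref{secConv} we define the
iteration and solve Problem \ref{prob1}. Section \ref{secNec} shows that weights are necessary for
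deterministic systems, and that Condition \ref{conG} cannot be replaced by the geometric control
condition.

\section{Carleman estimate for a controlled linear hyperbolic equation}\label{secCar}

All functions in this section are deterministic and scalar. Put $\cP=\partial_t^2-\Delta$,
$Q_s=(s,T)\times G$ and
\[
\mathcal X_s=C([s,T];H^1_0(G))\cap C^1([s,T];L^2(G)).
\]
We write $\|\cdot\|$ for the $L^2$ norm over the space-time domain of a function. Consider
\begin{equation}\label{eqLin}
\cP y=f+\chi_{G_0}h\ \text{ in }Q_s,\qquad y\in\mathcal X_s,\qquad y(T)=y_t(T)=0 .
\end{equation}

\begin{theorem}\label{thmCar}
Assume Condition \ref{conG}. There are a Lipschitz function $\varphi\ge1$ on $\overline Q$ and
constants $C>0$, $\lambda_0\ge e^4$, $\alpha_0\in(0,1/4]$ with the following property. Let
$\lambda\ge\lambda_0$, $s\in[0,T)$, $\alpha\in[0,\alpha_0]$, and
\begin{equation}\label{eqWeights}
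\theta=e^{\lambda\varphi},\qquad \rho=\big(1+\lambda(t-s)\big)^{\alpha}.
\end{equation}
Then there is a bounded linear map $f\mapsto(y,h)$, from $L^2(Q_s)$ to
$\mathcal X_s\times L^2((s,T)\times G_0)$, that solves \eqref{eqLin} and satisfies
\begin{equation}\label{eqCar}
\lambda\|(\rho\theta)^{-1}Dy\|^2+\|(\rho\theta)^{-1}h\|^2\le C\|(\rho\theta)^{-1}f\|^2 .
\end{equation}
If $s=0$, then also $y(0)=y_t(0)=0$.
\end{theorem}

\begin{corollary}\label{corTrace}
For $\lambda\ge\lambda_0$ and $s\in[0,T)$ there is a bounded linear map $f\mapsto(y,h)$, between
the same spaces, that solves \eqref{eqLin} and satisfies
\begin{equation}\label{eqTrace}
\|\theta^{-1}Dy\|^2+\sup_{t\in[s,s+1/\lambda]\cap[s,T]}|(\theta^{-1}Dy)(t)|_{L^2(G)}^2
+\lambda^{-1}\|\theta^{-1}h\|^2\le \frac{C}{(\log\lambda)^{\alpha_0}}\|\theta^{-1}f\|^2 .
\end{equation}
\end{corollary}

\begin{remark}
The Cauchy data at $t=s$ are free in Corollary \ref{corTrace}. In Section \ref{secConv} they
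become the diffusion terms. With $\alpha=0$, the estimate \eqref{eqCar} and the energy inequality
bound these data only by $C\|\theta^{-1}f\|$. That would restrict us to a small Lipschitz constant
of $F$ with respect to $Dv$.
\end{remark}

Constants denoted by $C$ or $c$ are positive and may vary. In this section they are independent
of $\lambda$, $s$, $\alpha$ and of the functions being estimated.

We need two local results. Give $\R\times\overline G$ the Lorentzian metric
$\langle(\tau,\xi),(\tau,\xi)\rangle=|\xi|^2-\tau^2$. Let $\bn$, $\bn^2$ and $\Box=-\cP$ be the
corresponding gradient, Hessian and Laplacian. Let $\psi$ be smooth on $\R\times\overline G$ and
independent of $t$ for large $|t|$. Let $U$ be relatively open, with compact closure in
$(0,T)\times\overline G$. We call $(\psi,U)$ \emph{admissible} if $\psi$ is null-convex with
$d\psi\neq0$ on $\overline U$, and $\partial_\nu\psi\le0$ on $\overline U\cap\Sigma$. Set
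\[
\ell=\lambda e^{\mu\psi},\qquad P_\ell=e^{\ell}\cP e^{-\ell},\qquad
[v]=\big(v_t^2+|\nabla v|^2+\lambda^2v^2\big)^{1/2}.
\]
The formal adjoint of $P_\ell$ is $P_{-\ell}=e^{-\ell}\cP e^{\ell}$. Let $\mathcal V(U,s)$ be the
space of smooth functions that vanish on $\Sigma$ and have compact support in $U\cap\{t\ge s\}$. We
extend $\rho$ by $1$ for $t<s$.

\begin{lemma}\label{lemLocal}
Let $(\psi,U)$ be admissible. For every sufficiently large $\mu$ there are $C,\lambda_0>0$ and
$\alpha_0\in(0,1/4]$ such that, for $\lambda\ge\lambda_0$, $s\in\R$ and $\alpha\in[0,\alpha_0]$,
\begin{equation}\label{eqLocal}
\lambda\|\rho[v]\|^2\le C\|\rho P_\ell v\|^2,\qquad v\in\mathcal V(U,s).
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: the classical estimate} (cf.\ \cite[Chapter XXVIII]{Ho85}).
Finsler's lemma \cite{Fi37} says that if a quadratic form $A$ is positive on the nonzero null
vectors of a quadratic form $B$, then $A-mB$ is positive definite for some $m\in\R$. The set of
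such $m$ is convex. A partition of unity therefore gives a smooth function $m$ such that
$\bn^2\psi-m\langle\cdot,\cdot\rangle$ is positive definite on $\overline U$.

Let $w\in\mathcal V(U,s)$. Put $q=\langle\bn\ell,\bn\ell\rangle$, $\Psi=2\mu\ell m$ and
\[
I_1=\Box w+qw,\qquad I_2=-2\langle\bn\ell,\bn w\rangle-(\Box\ell-\Psi)w .
\]
Then $I_1+I_2=-P_\ell w+\Psi w$. We have
\[
\operatorname{div}\big(2\langle\bn\ell,\bn w\rangle\bn w-\langle\bn w,\bn w\rangle\bn\ell\big)
=2\Box w\langle\bn\ell,\bn w\rangle+2\bn^2\ell(\bn w,\bn w)-\Box\ell\,\langle\bn w,\bn w\rangle .
\]
Using this identity and integrating the other products by parts, we find
\begin{align*}
\int I_1I_2={}&\int\big[2\bn^2\ell(\bn w,\bn w)-\Psi\langle\bn w,\bn w\rangle\big]
-\int_\Sigma\partial_\nu\ell\,|\partial_\nu w|^2\\
&+\int\big[2\bn^2\ell(\bn\ell,\bn\ell)+\Psi q-\tfrac12\Box(\Box\ell-\Psi)\big]w^2 .
\end{align*}
The boundary term is nonnegative. Since $\bn^2\ell=\mu\ell(\bn^2\psi+\mu\,d\psi\otimes d\psi)$, the
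first integrand is at least $c\mu\ell(w_t^2+|\nabla w|^2)$. With $q_0=\langle\bn\psi,\bn\psi\rangle$,
\begin{align*}
2\bn^2\ell(\bn\ell,\bn\ell)+\Psi q
&=2(\mu\ell)^3\big[(\bn^2\psi-m\langle\cdot,\cdot\rangle)(\bn\psi,\bn\psi)+2mq_0+\mu q_0^2\big]\\
&\ge2(\mu\ell)^3(c-m^2/\mu),
\end{align*}
where $c$ does not depend on $\mu$. Fix $\mu$ so large that the last factor is positive on
$\overline U$. The remaining coefficient of $w^2$ is $O(\lambda)$, and so is $\Psi$. Hence, for
large $\lambda$,
\begin{equation}\label{eqBasic}
\lambda\|[w]\|^2+\|I_1\|^2+\|\langle\bn\ell,\bn w\rangle\|^2\le C\|P_\ell w\|^2 .
\end{equation}

{\it Step 2: two Hardy inequalities.}
Let $r=t-s+1/\lambda$, so that $1/r\le\lambda$ on the support of $w$. We claim that
\begin{equation}\label{eqHardy}
\|r^{-1}\ell_tw\|+\|r^{-1}w_t\|+\|r^{-2}w\|\le C\|P_\ell w\| .
\end{equation}
An integration by parts gives
\[
\int\langle\bn\ell,\bn w\rangle\frac{\ell_tw}{r}
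=-\frac12\|r^{-1}\ell_tw\|^2-\frac12\int\frac{\operatorname{div}(\ell_t\bn\ell)}{r}\,w^2 .
\]
The last integral is at most $C\lambda^3\|w\|^2$ in absolute value. So \eqref{eqBasic} bounds the
first term of \eqref{eqHardy}.

Next, multiply $I_1=-w_{tt}+\Delta w+qw$ by $-2w_t/r$ and by $w/r^2$, and integrate:
\begin{align*}
-2\int I_1\frac{w_t}{r}&=\int\frac{w_t^2+|\nabla w|^2-qw^2}{r^2}+\int\frac{q_tw^2}{r},\\
\int I_1\frac{w}{r^2}&=\int\frac{w_t^2-|\nabla w|^2+qw^2}{r^2}-3\int\frac{w^2}{r^4}.
\end{align*}
Since $|q_t|/r\le C\lambda^3$, the sum of these identities yields
\[
2\|r^{-1}w_t\|^2-3\|r^{-2}w\|^2\le\|I_1\|\big(2\|r^{-1}w_t\|+\|r^{-2}w\|\big)+C\lambda^3\|w\|^2 .
\]
As $w=0$ at $t=s$, we have $\int r^{-4}w^2=\frac23\int r^{-3}ww_t$, and so
$\|r^{-2}w\|\le\frac23\|r^{-1}w_t\|$. The left-hand side above is thus at least
$\frac23\|r^{-1}w_t\|^2$. Together with \eqref{eqBasic}, this proves \eqref{eqHardy}.

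{\it Step 3: the factor $\rho$.}
Take $w=\rho v$. Since $\rho_t=\alpha\rho/r$ for $t>s$,
\[
\rho P_\ell v-P_\ell w=-\frac{2\alpha}{r}(w_t-\ell_tw)+\frac{\alpha^2+\alpha}{r^2}\,w .
\]
By \eqref{eqHardy}, the right-hand side has norm at most $C\alpha\|P_\ell w\|$. For small $\alpha_0$
we get $\|P_\ell w\|\le2\|\rho P_\ell v\|$. Finally $\rho[v]\le C[w]$, so \eqref{eqBasic} gives
\eqref{eqLocal}.
\end{proof}

The second lemma turns \eqref{eqLocal} into local solvability, with the gain of one derivative.

\begin{lemma}\label{lemSolve}
Let $\psi,U,\mu,\alpha_0$ be as in Lemma \ref{lemLocal}, and let $B\subset U$ be compact. For all
large $\lambda$, all $s\in[0,T)$ and all $\alpha\in[0,\alpha_0]$, there is a linear map that sends
each $f\in L^2(Q_s)$ supported in $B$ to a function $y\in\mathcal X_s$ supported in $U$, with
\begin{equation}\label{eqSolve}
\|(\rho e^{\ell})^{-1}Dy\|+\|(\rho e^{\ell})^{-1}(\cP y-f)\|
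\le C\lambda^{-1/2}\|(\rho e^{\ell})^{-1}f\| .
\end{equation}
\end{lemma}

\begin{proof}
Put $s'=s-1/\lambda$. In this proof $\rho$ is the weight attached to $s'$. On $\{t\ge s\}$ it
differs from the weight attached to $s$ by a factor of at most $2$. Extend $f$ by zero, and choose
a relatively open set $U'$ with $B\subset U'$ and $\overline{U'}\subset U$.

{\it Step 1: lowering the estimate by one derivative.}
Let $Rg(t)=\int_0^\infty e^{-\lambda\tau}g(t-\tau)\,d\tau$, so that $R=(\lambda+\partial_t)^{-1}$.
Since $0\le\rho_t\le\lambda\rho/2$,
\begin{equation}\label{eqR}
\lambda\|\rho Rg\|\le2\|\rho g\|,\qquad\|\rho\,\partial_tRg\|\le3\|\rho g\| .
\end{equation}
Let $v\in\mathcal V(U',s')$ and $u=Rv$. Then $u$ is smooth, vanishes on the lateral boundary and
for $t\le s'$, and decays exponentially as $t\to\infty$. We have
$P_\ell u=R\big(P_\ell v+[\partial_t,P_\ell]u\big)$, and the commutator satisfies
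$|[\partial_t,P_\ell]u|\le C\lambda[u]$. Therefore
\[
\|\rho P_\ell u\|\le\|\rho RP_\ell v\|+C\|\rho[u]\| .
\]
Multiplying $P_\ell u$ by $\rho^2u$ and integrating, we obtain
\[
\|\rho\nabla u\|^2\le\|\rho u_t\|^2+\big(\|\rho P_\ell u\|+C\lambda\|\rho[u]\|\big)\|\rho u\| .
\]
By \eqref{eqR} this implies $\|\rho[u]\|\le C\|\rho v\|+C\lambda^{-1}\|\rho P_\ell u\|$. Hence, for
large $\lambda$,
\[
\|\rho[u]\|+\|\rho P_\ell u\|\le C\big(\|\rho v\|+\|\rho RP_\ell v\|\big).
\]
Take $\chi\in C_0^\infty(U)$ equal to $1$ on $U'$. Then $v=(\lambda+\partial_t)(\chi u)-\chi_tu$, so
$\|\rho v\|\le C\|\rho[\chi u]\|$ for large $\lambda$. Apply \eqref{eqLocal} to $\chi u$. Since
$|P_\ell(\chi u)|\le C(|P_\ell u|+[u])$, we can absorb the term $\|\rho v\|$ and arrive at
\begin{equation}\label{eqShift}
\lambda^{1/2}\|\rho v\|\le C\|\rho RP_\ell v\|,\qquad v\in\mathcal V(U',s').
\end{equation}

{\it Step 2: duality.}
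Put $A=\lambda^{-1/2}\|(\rho e^\ell)^{-1}f\|$. By \eqref{eqShift}, the functional
$\rho RP_\ell v\mapsto\int e^{-\ell}fv$ is well defined on a subspace of $L^2(\R\times G)$, with norm
at most $CA$. Let $p$ be its Riesz representative in the closure of this subspace. It depends
linearly on $f$. The function $w=R^*(\rho p)$ satisfies $w_t=\lambda w-\rho p$, and \eqref{eqR} gives
\begin{equation}\label{eqw}
\lambda\|\rho^{-1}w\|+\|\rho^{-1}w_t\|\le CA,\qquad
\int wP_\ell v=\int e^{-\ell}fv\quad\text{for }v\in\mathcal V(U',s').
\end{equation}

{\it Step 3: spatial regularity.}
Take $\chi_0,\chi_1\in C_0^\infty(U')$ with $\chi_0=1$ on $B$ and $\chi_1=1$ near the support of
$\chi_0$. Let $\zeta(t)$ vanish for $t\le s'$, equal $1$ for $t\ge s$, and satisfy
$|\zeta^{(j)}|\le C\lambda^j$ for $j=0,1,2$. Put $\beta=\rho^{-1}\zeta\chi_1$. If $v$ is smooth,
compactly supported in $\R\times\overline G$ and zero on the lateral boundary, then $\beta v$ is a
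test function in \eqref{eqw}. Moreover
\[
|P_\ell(\beta v)-\beta\cP v|\le C\lambda\rho^{-1}[v].
\]
Write $\lambda^2-\partial_t^2-\Delta=\cP-2\partial_t^2+\lambda^2$ and integrate the middle term by
parts once. Then \eqref{eqw} gives
\[
\Big|\int\beta w\,(\lambda^2-\partial_t^2-\Delta)v\Big|\le CA\,\|[v]\| .
\]
By density this holds for all $v\in H^2\cap H^1_0(\R\times G)$. The operator
$\lambda^2-\partial_t^2-\Delta$ maps this space onto $L^2$. So $\beta w$ coincides with the
Lax--Milgram solution of the corresponding Dirichlet problem. That is,
$\beta w\in H^1_0(\R\times G)$ and $\|[\beta w]\|\le CA$.

The function $y=e^{\ell}\zeta\chi_0w$ thus belongs to $H^1_0(\R\times G)$ and vanishes for $t\le s'$.
Also $\cP y\in L^2$, because the commutator with $\zeta$ contains only time derivatives. By
uniqueness of weak solutions of the wave equation, $y$ is a finite energy solution. For $t\ge s$,
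\[
e^{-\ell}(\cP y-f)=[P_{-\ell},\chi_0]w .
\]
This commutator and $e^{-\ell}|Dy|$ are both bounded by $C[w]$ on the support of $\chi_0$, and they
vanish elsewhere. This proves \eqref{eqSolve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCar}]
Put $\cK=[0,T]\times K$.

{\it Step 1: the weight.}
Choose a smooth $\varrho$ with $\partial_\nu\varrho=-1$ on $\Gamma$. Replacing $\phi$ by
$\phi-\varepsilon+\varepsilon^2\varrho$ with $\varepsilon>0$ small, we may assume that the inequality
in Condition \ref{conG}\,(iii) is strict. By compactness, the condition in this strict form is
stable under $C^2$-small perturbations. So it holds for some Morse function $\phi_1$.

The critical points $p_1,\dots,p_I$ of $\phi_1$ in $\cK\cap\{\phi_1\ge0\}$ lie in $Q$. We deal with
them by a second weight, as in \cite{Bu98}. Take a vector field that is nonzero and null at each
$p_i$, and is supported in small balls around these points which contain no other critical point.
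Let $\Theta_\varepsilon$ be its flow, and set $\phi_2=\phi_1\circ\Theta_\varepsilon$. For small
$\varepsilon>0$ the function $\phi_2$ satisfies the strict condition as well. Its critical points in
$\cK\cap\{\phi_2\ge0\}$ are among the points $p_i'=\Theta_{-\varepsilon}(p_i)$. Null-convexity gives
$\phi_1(\Theta_{\pm\varepsilon}(p_i))>\phi_1(p_i)$, that is,
\begin{equation}\label{eqTwo}
\phi_2(p_i)>\phi_1(p_i),\qquad\phi_1(p_i')>\phi_2(p_i').
\end{equation}
Finally let $\phi_0(t)=\varepsilon_0(T-|t-t_0|)\ge0$, with $\varepsilon_0>0$ so small that
$\phi_0<\phi_1$ on $\{t_0\}\times K$. Define
\[
\Phi=\max\{\phi_0,\phi_1,\phi_2\},\qquad\cK_j=\{p\in\cK\mid\phi_j(p)=\Phi(p)\},\quad j=0,1,2 .
\]
For $j=1,2$, the compact set $\cK_j$ lies in $\{\phi_j\ge0\}$. So it avoids $t=0$ and $t=T$, and by
\eqref{eqTwo} it contains no critical point of $\phi_j$. After extending $\phi_j$ in time, we find a
neighborhood $U_j$ of $\cK_j$ such that $(\phi_j,U_j)$ is admissible. The set $\cK_0$ avoids a strip
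$\{|t-t_0|\le2\delta\}$ with $\delta>0$.

Fix $\mu$ and $\alpha_0$ for which Lemma \ref{lemLocal} applies to both pairs, with
$\alpha_0\le\varepsilon_0\mu/2$. Put $\varphi=e^{\mu\Phi}$ and $\theta_j=\exp(\lambda e^{\mu\phi_j})$.
Then
\begin{equation}\label{eqCompare}
\theta_j\le\theta\ \text{ on }\overline Q,\qquad\theta_j=\theta\ \text{ on }\cK_j .
\end{equation}

{\it Step 2: an approximate solution.}
Using a fixed Borel partition of $\cK$, write $f=\chi_{G_0}f+f_0+f_1+f_2$ with $f_j$ supported in
$\cK_j$. For $j=1,2$, let $y_j$ be given by Lemma \ref{lemSolve} with source $f_j$.

Split $f_0=f_-+f_+$, where $f_-$ is supported in $\{t\le t_0-2\delta\}$ and $f_+$ in
$\{t\ge t_0+2\delta\}$. Solve $\cP y_-=f_-$ forward, with zero data at $t=s$. Solve $\cP y_+=f_+$
backward, with zero data at $t=T$. The weight $\rho\theta_0$ depends only on $t$. Its logarithmic
derivative is at least $\varepsilon_0\mu\lambda$ on $(s,t_0)$, and at most $-\varepsilon_0\mu\lambda/2$
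on $(\max\{s,t_0\},T)$. The energy inequality then gives, for large $\lambda$,
\[
\|(\rho\theta_0)^{-1}Dy_\pm\|_{L^2(Q_s\cap\{\pm(t-t_0)>0\})}
\le C\lambda^{-1}\|(\rho\theta_0)^{-1}f_\pm\| .
\]
Let $\zeta_\pm(t)$ be a fixed cutoff, equal to $1$ for $\pm(t-t_0)\ge2\delta$ and to $0$ for
$\pm(t-t_0)\le\delta$. Then $\cP(\zeta_\pm y_\pm)-f_\pm=2\zeta_\pm'\partial_ty_\pm+\zeta_\pm''y_\pm$.

Set $Sf=y_1+y_2+\zeta_-y_-+\zeta_+y_+$. This function has zero Cauchy data at $t=T$, and also at
$t=0$ if $s=0$. By \eqref{eqSolve} and \eqref{eqCompare}, there is a linear operator $\mathcal E$ with
\[
\cP Sf=f-\chi_{G_0}f+\mathcal Ef,\qquad
\|(\rho\theta)^{-1}DSf\|+\|(\rho\theta)^{-1}\mathcal Ef\|\le C\lambda^{-1/2}\|(\rho\theta)^{-1}f\| .
\]

{\it Step 3: the exact solution.}
For large $\lambda$, the operator $\mathcal E$ has norm at most $1/2$ in the weighted space. Put
$\tilde f=(I+\mathcal E)^{-1}f$, $y=S\tilde f$ and $h=-\tilde f|_{(s,T)\times G_0}$. These satisfy
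\eqref{eqLin} and \eqref{eqCar}. The map is bounded into $\mathcal X_s$ by the energy estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corTrace}]
Let $y\in\mathcal X_s$ with $\cP y\in L^2$, and put $e(t)=|(\theta^{-1}Dy)(t)|^2_{L^2(G)}$. The
first derivatives of $\log\theta$ are bounded by $C\lambda$. Multiplying $\cP y$ by $\theta^{-2}y_t$,
we obtain
\begin{equation}\label{eqEnergy}
|e'(t)|\le C\lambda e(t)+\lambda^{-1}|(\theta^{-1}\cP y)(t)|^2_{L^2(G)} .
\end{equation}
Let $M=(\log\lambda)^{1/2}\ge2$. Split $f=f'+f''$, where $f'$ is the part of $f$ in
$\{t>s+M/\lambda\}$.

For $f''$ take no control, and solve backward from $t=T$ with zero data. The solution vanishes for
$t\ge s+M/\lambda$, so \eqref{eqEnergy} gives $\sup e\le e^{CM}\lambda^{-1}\|\theta^{-1}f\|^2$.

If $s+M/\lambda\ge T$ there is nothing more to do. Otherwise apply Theorem \ref{thmCar} to $f'$ with
$\alpha=\alpha_0$. We have $\|(\rho\theta)^{-1}f'\|\le M^{-\alpha_0}\|\theta^{-1}f\|$ and
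$\rho\le C\lambda^{1/4}$. Hence the resulting pair $(y,h)$ satisfies
\[
\|\theta^{-1}Dy\|^2+\lambda^{-1}\|\theta^{-1}h\|^2\le C\lambda^{-1/2}\|\theta^{-1}f\|^2 .
\]
On $I=[s,s+1/\lambda]$ we have $\rho\le2$ and $\cP y=\chi_{G_0}h$. So \eqref{eqEnergy} and
\eqref{eqCar} yield
\[
\sup_Ie\le C\lambda\int_Ie\,dt+C\lambda^{-1}\|\theta^{-1}h\|^2_{L^2(I\times G_0)}
\le CM^{-2\alpha_0}\|\theta^{-1}f\|^2 .
\]
Add the two solutions. Both $e^{CM}\lambda^{-1}$ and $\lambda^{-1/2}$ are
$O((\log\lambda)^{-\alpha_0})$, and \eqref{eqTrace} follows.
\end{proof}

\section{A convergence result in determining the controls}\label{secConv}

We assume Condition \ref{conG} and take $\lambda\ge\lambda_0$. The results of Section \ref{secCar}
are applied to each of the $N$ components, so no constant depends on $N$. Let $e^{t\cA}$ be the wave
group on $\cH$, generated by $\cA(y,\hat y)=(\hat y,\Delta y)$, and let $\cB f=(0,f)$. For a source
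$f\in L^2_{\mathbb F}(0,T;L^2(G;\R^N))$, consider
\begin{equation}\label{eqLinS}
dY=\big[\cA Y+\cB(f+\chi_{G_0}h)\big]dt+V\,dW,\qquad Y(0)=Y_0,\quad Y(T)=Y_T .
\end{equation}
Put
\[
\mathbb X=L^2_{\mathbb F}(0,T;\cH)\times L^2_{\mathbb F}(0,T;\cH)\times
L^2_{\mathbb F}(0,T;L^2(G_0;\R^N)).
\]
The admissible set $\mathcal U(f,Y_0,Y_T)$ consists of all $X=(Y,V,h)\in\mathbb X$ that satisfy
\eqref{eqLinS} in the mild sense. With $|f|_\theta^2=\E\|\theta^{-1}f\|^2$, define
\begin{equation}\label{eqJ}
J(X)=|DY|^2_\theta+|DV|_\theta^2+\lambda^{-1}|h|_\theta^2 .
\end{equation}
Thus $J^{1/2}$ is an equivalent Hilbert norm on $\mathbb X$. Finally, set
\[
\mathcal S(Y)=\big(by,\sigma(DY)\big),\qquad\mathcal N(X)=F\big(DY,D(V-\mathcal S(Y))\big).
\]

The iteration is as follows.

1. Pick any $X^0\in\mathbb X$.

2. Given $X^i$, freeze the nonlinearity by setting $f^i=\mathcal N(X^i)$.

3. Let $X^{i+1}$ be the minimizer of $J$ on $\mathcal U(f^i,Y_0,Y_T)$.

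The next result shows that the third step makes sense.

\begin{proposition}\label{propMin}
For all $f$, $Y_0\in\cH$ and $Y_T\in L^2_{\mathcal F_T}(\Omega;\cH)$, the functional $J$ has a unique
minimizer $\mathcal M(f,Y_0,Y_T)$ on $\mathcal U(f,Y_0,Y_T)$. The map $\mathcal M$ is linear. There is
$C_0>0$, independent of $\lambda$, such that
\begin{align}
J(\mathcal M(f,0,0))&\le C_0(\log\lambda)^{-\alpha_0}|f|_\theta^2,\label{eqM1}\\
J(\mathcal M(0,Y_0,Y_T))&\le C_0\big(|Y_0|_\cH^2+\E|Y_T|^2_\cH\big).\label{eqM2}
\end{align}
If $f,Y_0,Y_T$ are deterministic, then the minimizer is deterministic with $V=0$, and
\eqref{eqM1} holds with $\lambda^{-1}$ in place of $(\log\lambda)^{-\alpha_0}$.
\end{proposition}

\begin{proof}
The admissible set is a closed affine subspace of $\mathbb X$. If it is nonempty, it has exactly one
element of least norm, characterized by orthogonality to $\mathcal U(0,0,0)$. This characterization
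is linear in the data. So it is enough to exhibit admissible triples with the stated bounds.

Let first $Y_0=Y_T=0$. Regard $f$ as a random variable in $L^2(Q;\R^N)$ and apply the martingale
representation theorem:
\[
f(t)=\E f(t)+\int_0^Tk(t,s)\,dW(s),\qquad
|f|_\theta^2=\|\theta^{-1}\E f\|^2+\E\int_0^T\|\theta^{-1}k(\cdot,s)\|^2ds .
\]
Here $k(\cdot,s)$ is $\mathcal F_s$-measurable. As $f$ is adapted, $k(t,s)=0$ for a.e.\ $t<s$.

Apply Theorem \ref{thmCar}, with $s=0$ and $\alpha=0$, to $\E f$. Denote the resulting state
$(y,y_t)$ by $Z_0$ and the control by $h_0$. For $s\in[0,T)$, let $\underline s$ be the largest
multiple of $1/\lambda$ not exceeding $s$. Apply Corollary \ref{corTrace}, with initial time
$\underline s$, to $k(\cdot,s)$. Denote the state by $Z(\cdot,s)$ and the control by $\eta(\cdot,s)$.
Only finitely many bounded operators are used, so these are progressively measurable in
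$(s,\omega)$. Define
\[
Y(t)=Z_0(t)+\int_0^tZ(t,s)\,dW(s),\qquad V(s)=Z(s,s),\qquad
h(t)=h_0(t)+\int_0^t\eta(t,s)\,dW(s).
\]
For $t\ge s$, Duhamel's formula reads
\[
Z(t,s)=e^{(t-s)\cA}V(s)+\int_s^te^{(t-\tau)\cA}\cB\big(k(\tau,s)+\chi_{G_0}\eta(\tau,s)\big)d\tau .
\]
Integrate with respect to $dW(s)$ and use the stochastic Fubini theorem. This shows that $Y$ is the
mild solution of the equation in \eqref{eqLinS} with $Y(0)=0$. Also $Y(T)=0$, because $Z_0(T)=0$ and
$Z(T,s)=0$. By the It\^o isometry,
\begin{align*}
J(Y,V,h)\le{}&\|\theta^{-1}DZ_0\|^2+\lambda^{-1}\|\theta^{-1}h_0\|^2\\
&+\E\int_0^T\Big(\|\theta^{-1}DZ(\cdot,s)\|^2+|\theta(s)^{-1}DZ(s,s)|^2_{L^2(G)}
+\lambda^{-1}\|\theta^{-1}\eta(\cdot,s)\|^2\Big)ds .
\end{align*}
Since $s\in[\underline s,\underline s+1/\lambda]$, the estimates \eqref{eqCar} and \eqref{eqTrace}
give \eqref{eqM1}. If $f$ is deterministic then $k=0$, and the bound is
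$C\lambda^{-1}|f|^2_\theta$.

For general data, let
\[
Y^+(t)=e^{t\cA}Y_0,\qquad Y^-(t)=e^{(t-T)\cA}\,\E[Y_T\mid\mathcal F_t].
\]
Take a smooth $\zeta(t)$ equal to $1$ near $0$ and to $0$ near $T$, and put
\begin{align*}
Y^\sharp&=\zeta Y^++(1-\zeta)Y^-+\big(0,\zeta'(y^+-y^-)\big),\\
f^\sharp&=2\zeta'(\hat y^+-\hat y^-)+\zeta''(y^+-y^-).
\end{align*}
The martingale representation of $Y_T$ provides $V^\sharp$ with
$(Y^\sharp,V^\sharp,0)\in\mathcal U(f^\sharp,Y_0,Y_T)$. The mean square norms of $Y^\sharp$, $V^\sharp$
and $f^\sharp$ are bounded by $C(|Y_0|^2_\cH+\E|Y_T|_\cH^2)$. Hence
\[
(Y^\sharp,V^\sharp,0)+\mathcal M(f-f^\sharp,0,0)\in\mathcal U(f,Y_0,Y_T).
\]
Taking $f=0$ and using $\theta\ge1$, we get \eqref{eqM2}.

Finally, let the data be deterministic. If $(Y,V,h)$ is admissible, so is $(\E Y,0,\E h)$, and by
Jensen's inequality its value of $J$ is not larger. The last assertion follows from uniqueness.
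\end{proof}

We can now state the main result.

\begin{theorem}\label{thmMain}
Assume Conditions \ref{conF} and \ref{conG}. Fix $\lambda\ge\lambda_0$ so large that
\[
\kappa:=C_0L^2(2+3L)^2(\log\lambda)^{-\alpha_0}<1 .
\]
Let $Y_0\in\cH$ and $Y_T\in L^2_{\mathcal F_T}(\Omega;\cH)$. There is $X^*=(Y^*,V^*,h^*)\in\mathbb X$
such that, for every initial guess $X^0$,
\[
J(X^i-X^*)\le\kappa^{\,i}J(X^0-X^*),\qquad i\ge0 .
\]
The solution of \eqref{eqS} with the controls $h^*$ and $v^*=V^*-\mathcal S(Y^*)$ is $Y^*$, and it
satisfies $Y^*(T)=Y_T$. In particular, \eqref{eqS} is exactly controllable in $\cH$ at time $T$.
The map $(Y_0,Y_T)\mapsto(h^*,v^*)$ is globally Lipschitz.
\end{theorem}

\begin{proof}
Condition \ref{conF} gives the pointwise bound
$|D(\mathcal S(Y)-\mathcal S(\tilde Y))|\le3L|D(Y-\tilde Y)|$. Hence, again pointwise,
\[
|\mathcal N(X)-\mathcal N(\tilde X)|
\le L(2+3L)\big(|D(Y-\tilde Y)|^2+|D(V-\tilde V)|^2\big)^{1/2}.
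\]
The iteration is $X^{i+1}=\mathcal T(X^i)$, where $\mathcal T(X)=\mathcal M(\mathcal N(X),Y_0,Y_T)$.
By linearity,
\[
\mathcal T(X)-\mathcal T(\tilde X)=\mathcal M\big(\mathcal N(X)-\mathcal N(\tilde X),0,0\big).
\]
So \eqref{eqM1} yields $J(\mathcal T(X)-\mathcal T(\tilde X))\le\kappa J(X-\tilde X)$. Banach's theorem
gives the fixed point $X^*$ and the rate of convergence.

The triple $X^*$ satisfies \eqref{eqLinS} with $f=F(DY^*,Dv^*)$ and $V^*=\mathcal S(Y^*)+v^*$. This
is \eqref{eqS}, together with $Y^*(T)=Y_T$.

If $\tilde X^*$ is the fixed point for other data $(\tilde Y_0,\tilde Y_T)$, then \eqref{eqM1} and
\eqref{eqM2} give
\[
(1-\kappa^{1/2})^2J(X^*-\tilde X^*)\le C_0\big(|Y_0-\tilde Y_0|^2_\cH+\E|Y_T-\tilde Y_T|_\cH^2\big).
\]
Since $\mathcal S$ is Lipschitz, the last assertion follows.
\end{proof}

\begin{corollary}\label{corDet}
Assume Condition \ref{conG}. Let $F(t,x,p)$ be measurable and $L$-Lipschitz in $p$, with
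$F(\cdot,\cdot,0)\in L^2(Q)$. For all $Y_0,Y_T\in\cH$ there is $h\in L^2(Q_0;\R^N)$ that steers
\eqref{eqD} from $Y_0$ to $Y_T$, and
\[
\|h\|\le e^{C(1+L^2)}\big(|Y_0|_\cH+|Y_T|_\cH+\|F(\cdot,\cdot,0)\|\big).
\]
The constant $C$ depends only on $G$, $G_0$ and $T$.
\end{corollary}

\begin{proof}
By the last part of Proposition \ref{propMin}, the map $\mathcal T$ preserves the closed subspace of
deterministic triples with $V=0$. On it,
$J(\mathcal T(X)-\mathcal T(\tilde X))\le C_0L^2\lambda^{-1}J(X-\tilde X)$. Take
$\lambda=\lambda_0+4C_0L^2$. The fixed point satisfies $J(X^*)\le4J(\mathcal T(0))$. We conclude from
Proposition \ref{propMin} and the bounds $1\le\theta\le e^{C\lambda}$.
\end{proof}

\begin{remark}
Boundary controllability follows. Let $G\subset\R^n$, let $\Gamma_0\subset\Gamma$ be relatively open
and contain $\{x\in\Gamma\mid(x-x_0)\cdot\nu>0\}$, and let $T>2\max_{\overline G}|x-x_0|$. Enlarge $G$
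by moving $\Gamma$ outward by a small smooth nonnegative function that is positive exactly on
$\Gamma_0$. Extend $F$ and the data by zero, and use the added part as control region. Then
$K=\overline G$, and Remark \ref{rkG} applies. The restriction to $G$ of the trajectory given by
Corollary \ref{corDet} solves the equation without internal control. It joins $Y_0$ to $Y_T$, and its
trace belongs to $C([0,T];H^{1/2}(\Gamma))$ and vanishes outside $\Gamma_0$.
\end{remark}

\section{Necessity of weights for \texorpdfstring{Problem~\ref{prob1}}{Problem 1}}\label{secNec}

In this section everything is deterministic, and $G_0$ and $T$ are arbitrary. We show that the
weighted iteration succeeds whenever a uniform result like Corollary \ref{corDet} is true. Let
$\mathcal Y$ be the space of scalar $y\in\mathcal X_0$ with $\cP y\in L^2(Q)$ and with zero Cauchy data
at both $t=0$ and $t=T$.

\begin{theorem}\label{thmNec}
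The following statements are equivalent.
\begin{enumerate}[\rm(a)]
\item For every $L>0$ there is $C_L$ such that, for all $N$ and all $F,Y_0,Y_T$ as in
Corollary \ref{corDet}, some control steers \eqref{eqD} from $Y_0$ to $Y_T$ with
$\|h\|\le C_L(|Y_0|_\cH+|Y_T|_\cH+\|F(\cdot,\cdot,0)\|)$.
\item For every $\kappa>0$ there are a positive function $\theta$, with $\theta^{\pm1}\in L^\infty(Q)$,
and a bounded linear map $L^2(Q)\ni f\mapsto(y,h)\in\mathcal Y\times L^2(Q_0)$ such that
\[
\cP y=f+\chi_{G_0}h,\qquad\|\theta^{-1}Dy\|\le\kappa\|\theta^{-1}f\| .
\]
\end{enumerate}
\end{theorem}

The weight comes from a separation argument. Such arguments are known from the equivalence of
vector-valued and weighted inequalities \cite{RdF84}, and from the lossless S-procedure \cite{MT93}.

\begin{proof}
Assume (b) with $\kappa=1/(2L)$, and write $y=Sf$, acting on each component. Let $y^\sharp$ and
$f^\sharp$ be as in the proof of Proposition \ref{propMin}. The map
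$y\mapsto y^\sharp+S(F(Dy)-f^\sharp)$ is a contraction for the norm $\|\theta^{-1}Dy\|$, and its fixed
point gives (a).

Assume (a), and fix $L=1/\kappa$. Call $(z,g)$ a \emph{dual pair} if $z$ and $g$ are square
integrable on $Q$ and
\[
\int_Qz\,\cP y=\int_Qg\cdot Dy\qquad\text{for all }y\in\mathcal Y .
\]

{\it Step 1: a vector-valued inequality.}
Let $(z_j,g_j)$, $1\le j\le N$, be dual pairs, and put $z=(z_j)$, $g=(g_j)$. Define a field of linear
maps by
\[
B\xi=\min\Big\{1,\frac{L|z|}{|g|}\Big\}\frac{g\cdot\xi}{|z|^2}\,z ,
\]
with $B=0$ where $z=0$ or $g=0$. Then $|B|\le L$, and
\[
|g-B^*z|^2=(|g|-L|z|)_+^2\le(|g|^2-L^2|z|^2)_+ .
\]
Apply (a) with $F(p)=Bp+z$ and zero data. Together with the energy estimate, it gives
$y\in\mathcal Y^N$ and $h$ such that $\cP y=BDy+z+\chi_{G_0}h$ and $\|Dy\|+\|h\|\le C\|z\|$. Here $C$ is
independent of $N$, $z$ and $g$. Testing against $z$, we get
$\|z\|^2=\int_Q(g-B^*z)\cdot Dy-\int_{Q_0}z\cdot h$. Hence there is $C_1$, independent of $N$ and of
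the pairs, such that
\begin{equation}\label{eqVec}
\int_Q|z|^2\le C_1\int_Q(|g|^2-L^2|z|^2)_++C_1\int_{Q_0}|z|^2 .
\end{equation}

{\it Step 2: the weight.}
Let $\mathcal W=\{w\in L^\infty(Q)\mid0\le w\le C_1\}$, a convex weak-$*$ compact set. Each scalar dual
pair defines a weak-$*$ continuous affine function
\[
\Lambda_{z,g}(w)=\int_Qw\,(|g|^2-L^2z^2)+C_1\int_{Q_0}z^2-\int_Qz^2 .
\]
Take finitely many pairs and numbers $c_j\ge0$. Applied to the pairs $\sqrt{c_j}\,(z_j,g_j)$, the
inequality \eqref{eqVec} says that $\max_{\mathcal W}\sum_jc_j\Lambda_{z_j,g_j}\ge0$. Therefore the
compact convex set $\{(\Lambda_{z_j,g_j}(w))_j\mid w\in\mathcal W\}\subset\R^N$ cannot be strictly
separated from the closed positive orthant, and so meets it. By the finite intersection property,
one $w\in\mathcal W$ satisfies $\Lambda_{z,g}(w)\ge0$ for all dual pairs. With $\theta^2=w+\kappa^2$ and
$\beta^2=\kappa^2C_1$, this implies
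\begin{equation}\label{eqDual}
\|\theta z\|^2\le\kappa^2\|\theta g\|^2+\beta^2\|z\|^2_{L^2(Q_0)}\quad\text{for every dual pair.}
\end{equation}

{\it Step 3: duality.}
By \eqref{eqDual}, the functional $(\kappa\theta g,\beta z|_{Q_0})\mapsto\int_Qzf$ is well defined, with
norm at most $\|\theta^{-1}f\|$. Its Riesz representative yields $(p,h)$, linear in $f$, such that
\[
\kappa^{-2}\|\theta^{-1}p\|^2+\beta^{-2}\|h\|^2\le\|\theta^{-1}f\|^2,\qquad
\int_Qzf+\int_{Q_0}zh-\int_Qg\cdot p=0
\]
for every dual pair. By the energy estimate, the space
\[
\mathcal R=\{(Dy,h',\cP y-\chi_{G_0}h')\mid y\in\mathcal Y,\ h'\in L^2(Q_0)\}
\]
is closed in the product of the $L^2$ spaces. Its orthogonal complement consists of the triples
$(-g,z|_{Q_0},z)$, where $(z,g)$ is a dual pair. Thus $(p,h,f)\in\mathcal R$, which is (b).
\end{proof}

\begin{example}\label{exTorus}
Let $G=\R^2/\mathbb Z^2$. Let $G_0$ be the union of the open discs of radius $2/5$ around $(0,0)$ and
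of radius $1/4$ around $(1/2,1/2)$. Every geodesic meets $G_0$. This is clear for horizontal, vertical
and irrational directions, and any other geodesic passes within $1/(2\sqrt2)<2/5$ of the origin. So the
geometric control condition holds for large $T$, and the linear wave equation is exactly controllable
\cite{BLR92}. We claim that (a) nevertheless fails for every $T$.

The lifted discs have disjoint closures. Let $d(x)$ be the distance to $G_0$, and put
$K'=\{d\ge\delta\}$ with $\delta>0$ small. Each $x\in K'$ is the midpoint of a short segment in $K'$
whose endpoints lie in $\{d>\delta\}$. If $d(x)=\delta$, take it tangent to the circle $\{d=\delta\}$.
Let $e$ be its unit direction. A product of a cutoff along the segment and a narrow cutoff across it
gives a smooth function $a$, supported in $\{d>0\}$, such that $a(x)=1$ and $e\cdot\nabla a$ is
supported in $K'$. By compactness, finitely many such pairs $(a_j,e_j)$ satisfy $\sum a_j^2\ge1/2$ on
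$K'$. Hence, for some $M$,
\[
\sum_j|e_j\cdot\nabla a_j|^2\le M^2\sum_ja_j^2\qquad\text{on }G .
\]
In the local chart that contains the support of $a_j$, set
\[
z_j=a_je^{\mathrm ik(t-e_j\cdot x)},\qquad
\gamma_j=-\big(2e_j\cdot\nabla a_j+\mathrm ik^{-1}\Delta a_j\big)e^{\mathrm ik(t-e_j\cdot x)}.
\]
Then $\cP z_j=-\partial_t\gamma_j$. So the real and imaginary parts of $(z_j,(0,\gamma_j,0))$ are dual
pairs. For this family, $|z|^2=\sum a_j^2$, $z=0$ on $Q_0$, and $|g|\le2M|z|+O(1/k)$. Letting
$k\to\infty$ contradicts \eqref{eqVec} with $L=2M$.
\end{example}

\section{Concluding remarks}

Under Condition \ref{conG}, no globally Lipschitz term in the state and its first derivatives can
destroy exact controllability in the energy space. This holds for deterministic and for stochastic
wave equations, and in the latter case the drift may depend on the diffusion controls. One
Carleman-weighted iteration gives the existence of the controls, their Lipschitz dependence on the
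data, and a geometric rate of approximation.

Some questions are not settled here. Theorem \ref{thmNec} produces measurable weights, and we do not
know whether they force the existence of a smooth null-convex function. That theorem and
Example \ref{exTorus} concern systems, with a cost independent of their size. We have not treated
superlinear growth in $y_t$ or $\nabla y$, nor an additional drift in the first equation of
\eqref{eqS}. Finally, the logarithmic gain in \eqref{eqTrace} is enough for convergence, but we do not
expect it to be optimal.

\end{document}
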